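\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Invariant subspaces of von Neumann tuples]{Uniform dual algebras and invariant subspaces of von Neumann tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A commuting tuple of operators is called polynomially bounded if it satisfies von Neumann's inequality, up to a constant, over the polydisk or the ball. We prove that such a tuple on a Hilbert space, or on any reflexive Banach space, has a nontrivial invariant subspace whenever its Taylor spectrum is dominating. This settles a problem left open by Ambrozie and M\"uller. We also prove that a weak-* closed unital algebra of Hilbert space operators is reflexive and has property $\mathbb{A}_1$ whenever its norm is equivalent to the spectral radius. Neither result assumes the existence of a dilation.
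\end{abstract}

\maketitle

\section{Introduction}

Our subject is the existence of common invariant subspaces for commuting operators with a large joint spectrum. For one contraction this is governed by a theorem of Brown, Chevreau and Pearcy \cite{BCP79}, and we will prove the corresponding theorem in several variables.

Let $\Omega$ be the open unit polydisk or the open unit ball in $\mathbb{C}^d$. A commuting tuple $T=(T_1,\ldots,T_d)$ of operators on a complex Banach space is \textbf{polynomially bounded} over $\Omega$ if there is a constant $\kappa$ such that
\[
\|p(T)\|\leq\kappa\sup_{z\in\Omega}|p(z)|
\]
for every polynomial $p$. It is a \textbf{von Neumann tuple} if we can take $\kappa=1$. The Taylor spectrum $\sigma(T)$ is \textbf{dominating} if every $f$ in $H^\infty(\Omega)$ satisfies $\|f\|_\infty=\sup\{|f(\lambda)|:\lambda\in\sigma(T)\cap\Omega\}$.

Does every von Neumann tuple on a Hilbert space with dominating Taylor spectrum have a nontrivial invariant subspace? Ambrozie and M\"uller single this out in \cite{AM09} as the first unsolved question of the multivariable theory. They answer it for tuples of class $C_{00}$, and obtain more when the tuple has a dilation. Earlier, Albrecht and Ptak \cite{AP98} had treated doubly commuting contractions, and Didas \cite{Did05} had treated pairs with a normal boundary dilation over a strictly pseudoconvex set. Results under the stronger hypothesis that the Harte spectrum, or a part of it, is dominating can be found in \cite{Apo80}, \cite{Esc01} and \cite{KO04}.

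Our main result, Theorem \ref{thm:main}, gives an affirmative answer with no additional hypothesis. It applies to every polynomially bounded tuple with dominating Taylor spectrum on a reflexive Banach space.

On Hilbert space we prove more. Let $\cA$ be a weak-* closed unital operator algebra whose norm is equivalent to the spectral radius. When the two are equal, these are the uniform dual algebras studied by Cassier \cite{Cas89}. We show in Theorems \ref{thm:A1} and \ref{thm:reflexive} that every weak-* continuous functional on $\cA$ has the form $a\mapsto(ax,y)$, which is property $\mathbb{A}_1$, and that $\cA$ is reflexive. This covers every weak-* continuous representation of $H^\infty(G)$ that is bounded below, for every bounded open set $G$ in $\mathbb{C}^d$. It contains the reflexivity theorems of Olin and Thomson \cite{OT80}, Brown and Chevreau \cite{BC88} and Eschmeier \cite{Esc99}, all of which rely on a normal extension or dilation.

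The approach comes from Kennedy's work on isometric tuples \cite{Ken13}, which builds on \cite{BFP85} and \cite{Ber98}. Kennedy has no spectral theorem, and knows only that his algebra is isomorphic to a model algebra. He compensates by proving an approximate factorization property in the predual. The estimates are made in the model, and vectors are made approximately orthogonal to given ones by applying elements of the algebra itself. We follow the same plan with an algebra of functions as the model. His estimates use isometries with orthogonal ranges, which a commutative algebra does not contain. The new work here consists of finding substitutes that use commutativity instead.

Section \ref{sec:motivation} recalls the case of one operator, and Section \ref{sec:background} collects preliminaries. Section \ref{sec:factor} shows that a very weak form of approximate factorization implies exact factorization. Section \ref{sec:hilbert} verifies this hypothesis on Hilbert space and deduces reflexivity. Section \ref{sec:tuples} verifies it for tuples with dominating spectrum on a Banach space and proves the main result.

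\section{Motivation}\label{sec:motivation}

Let $T$ be a completely non-unitary contraction on a Hilbert space. Each pair of vectors $x,y$ determines a weak-* continuous functional $[x\otimes y]:f\mapsto(f(T)x,y)$ on $H^\infty$. If the spectrum of $T$ is dominating, then the functional calculus is isometric. Bercovici \cite{Ber88} and Chevreau \cite{Che88} proved that when the calculus is isometric, every weak-* continuous functional has the form $[x\otimes y]$. Factoring a point evaluation then produces an invariant subspace. For one polynomially bounded operator, invariant subspace and reflexivity theorems were obtained in \cite{AM04} and \cite{Rej08}, using function theory particular to the disk.

The vectors are constructed by a method of successive approximation due to Brown \cite{Bro78}. If $[x\otimes y]$ misses its target by $L$, we look for small vectors $u$ and $v$ such that
\[
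[(x+u)\otimes(y+v)]-[x\otimes y]=[u\otimes v]+[u\otimes y]+[x\otimes v]
\]
is close to $L$. There are two tasks: to approximate $L$ by $[u\otimes v]$, and to control the two cross terms. Property $\mathcal{X}_{0,1}$, which is established in \cite[Section 4]{Ken13} for absolutely continuous isometric $n$-tuples with $n\geq2$, says that both can be done with arbitrarily small error. We cannot hope for that much, since it fails for the unilateral shift. For a single contraction, both tasks are carried out inside the unitary dilation. In several variables there may be no dilation to work in.

\begin{example}
Parrott \cite{Par70} found a nilpotent von Neumann triple over the polydisk that has no commuting unitary dilation. Take its direct sum with a diagonal triple whose joint eigenvalues form a dense subset of the open polydisk. The result is a von Neumann triple with dominating spectrum and isometric $H^\infty$ functional calculus, and it still has no commuting unitary dilation.
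\end{example}

\section{Background and preliminaries}\label{sec:background}

All spaces are complex and nonzero, and invariant subspaces are closed. We write $r(a)$ for the spectral radius of $a$.

\subsection{Uniform dual algebras}

By a \textbf{uniform dual algebra} we mean a commutative unital Banach algebra $A$ whose norm $\|\cdot\|_\infty$ equals the spectral radius, together with an isometric predual $A_*$ for which multiplication is separately weak-* continuous. An example is $H^\infty(G)$, viewed as a weak-* closed subalgebra of $L^\infty(G)$.

We write $U$ for the closed unit ball of $A$, and regard the elements of $A$ as functions on its maximal ideal space $\Delta$. By the Hahn-Banach theorem, every $L$ in the unit ball of $A_*$ can be written as
\begin{equation}\label{eq:measure}
L(a)=\int_\Delta a\,\omega\,d\nu,\quad a\in A,
\end{equation}
where $\nu$ is a probability measure and $|\omega|\leq1$. The same theorem gives
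\begin{equation}\label{eq:distance}
\operatorname{dist}(L,\mathcal{C})=\max_{b\in U}\Big(\re L(b)-\sup_{M\in\mathcal{C}}\re M(b)\Big)
\end{equation}
for every $L$ in $A_*$ and every nonempty convex set $\mathcal{C}\subseteq A_*$. For $a$ in $A$, we define $a\cdot L$ in $A_*$ by $(a\cdot L)(b)=L(ab)$.

\begin{defn}
Let $H$ be a Hilbert space. A weak-* closed unital subalgebra $\cA$ of $B(H)$ is \textbf{$\kappa$-uniform} if $\|a\|\leq\kappa\,r(a)$ for every $a$ in $\cA$.
\end{defn}

\begin{lem}\label{lem:uniform}
A $\kappa$-uniform algebra, equipped with the norm $\|a\|_\infty=r(a)$ and its usual weak-* topology, is a uniform dual algebra.
\end{lem}

\begin{proof}
Commutativity is well known \cite{HZ68}: the entire function $e^{-za}be^{za}$ is bounded by $\kappa\,r(b)$, so it is constant. Hence $r$ is an equivalent algebra norm. The set $U=\{a:r(a)\leq1\}$ is bounded and closed under multiplication. By separate continuity, so is its weak-* closure. Every element of the closure is therefore power bounded, and so lies in $U$. By the bipolar theorem, $(\cA,r)$ is the dual of the space of weak-* continuous functionals with the norm $\|L\|=\sup_{a\in U}|L(a)|$.
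\end{proof}

Functionals on a $\kappa$-uniform algebra will always be given this norm.

\subsection{Slices}

Let $A$ be a uniform dual algebra. For $L$ in $A_*$ with $\|L\|\leq1$, and for $0<\epsilon<1$, we define the \textbf{slice}
\[
S(L,\epsilon)=\{b\in U:\re L(b)\geq1-\epsilon\}.
\]
This is a convex set. We keep these assumptions on $L$ and $\epsilon$ in the next three lemmas. The first is immediate from \eqref{eq:distance}.

\begin{lem}\label{lem:separate}
Let $\mathcal{C}\subseteq A_*$ be nonempty, convex and balanced, and suppose that $\|L-M\|>1-\epsilon$ for every $M$ in $\mathcal{C}$. Then there is $b$ in $S(L,\epsilon)$ such that $|M(b)|\leq\epsilon$ for every $M$ in $\mathcal{C}$.
\end{lem}

\begin{lem}\label{lem:divide}
Let $p$ be a product of $m\geq1$ elements of $S(L,\epsilon)$. Then there is $L'$ in $A_*$ such that $\|L'\|\leq1$ and $\|L-p\cdot L'\|\leq2m\epsilon$.
\end{lem}

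\begin{proof}
Represent $L$ as in \eqref{eq:measure}. Each $b$ in the slice satisfies $\int(1-|b|)\,d\nu\leq\epsilon$, so $\int(1-|p|)\,d\nu\leq m\epsilon$. For $a$ in $U$, this gives
\[
|L(a)|\leq\int|pa|\,d\nu+\int(1-|p|)\,d\nu\leq\|pa\|_\infty+m\epsilon.
\]
By \eqref{eq:distance}, the distance from $L$ to $\{p\cdot L':\|L'\|\leq1\}$ is at most $m\epsilon$.
\end{proof}

\begin{lem}\label{lem:products}
Let $m\geq2$ and $\epsilon\leq1/(256m^3)$, and suppose that $S=S(L,\epsilon)$ is nonempty. Then there is $L'$ in $A_*$ with $\|L'\|\leq1$ such that $|L'(p)|\geq1/2$ for every product $p$ of $m$ elements of $S$.
\end{lem}

\begin{proof}
Fix $a$ in $S$, and let $L'$ be given by Lemma \ref{lem:divide} for the product $a^{m-1}$. Then $\re L'(a^{m-1}b)\geq1-2m\epsilon$ for $b$ in $S$. Represent $L'$ as in \eqref{eq:measure}, and let $w$ be the complex conjugate of $\omega a^{m-1}$. For $b$ in $S$,
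\[
\int|b-w|^2\,d\nu\leq2-2\re L'(a^{m-1}b)\leq4m\epsilon.
\]
This holds in particular for $b=a$, so $\int|b-a|\,d\nu\leq4\sqrt{m\epsilon}$ for every $b$ in $S$. If $p=b_1\cdots b_m$ with each $b_j$ in $S$, then $|p-a^m|\leq\sum_j|b_j-a|$. Hence
\[
|L'(p)|\geq1-2m\epsilon-4m\sqrt{m\epsilon}\geq1/2.\qedhere
\]
\end{proof}

\subsection{Representations}

Let $X$ be a Banach space, and write $(x,y)$ for the pairing of $x$ in $X$ with $y$ in $X^*$. If $X$ is a Hilbert space, we identify $X^*$ with $X$ by the inner product. A \textbf{$\kappa$-representation} of a uniform dual algebra $A$ is a unital homomorphism $\Phi:A\to B(X)$ with $\|\Phi\|\leq\kappa$ such that all of the functionals
\[
[x\otimes y](a)=(\Phi(a)x,y),\quad a\in A,
\]
belong to $A_*$. We abbreviate $\Phi(a)x$ to $ax$ and $\Phi(a)^*y$ to $a^*y$. Note that $\kappa\geq1$, that $\|[x\otimes y]\|\leq\kappa\|x\|\|y\|$, and that by commutativity,
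\begin{equation}\label{eq:module}
[ax\otimes y]=[x\otimes a^*y]=a\cdot[x\otimes y].
\end{equation}
The inclusion of a $\kappa$-uniform algebra in $B(H)$ is a $\kappa$-representation.

An equivalent norm $\|\cdot\|_0$ on $X$ is \textbf{admissible} if $\|ax\|_0\leq\kappa\|x\|_0$ for $a$ in $U$ and $x$ in $X$. The original norm is admissible, and a different one will be needed only for Lemma \ref{lem:maximum}. The norm on $X^*$ is never changed.

\begin{defn}
Let $0<\epsilon<1$. A $\kappa$-representation has \textbf{property $\cF(\epsilon)$} for an admissible norm $\|\cdot\|_0$ if, given $L$ in $A_*$ with $\|L\|\leq1$, there are $u$ in $X$ and $v$ in $X^*$ such that
\[
\|u\|_0\leq1,\qquad\|v\|\leq1,\qquad\|L-[u\otimes v]\|\leq1-\epsilon.
\]
\end{defn}

\begin{lem}\label{lem:failure}
If property $\cF(\epsilon)$ fails, then there is $L$ in $A_*$ with $\|L\|\leq1$ such that for every $x$ in $X$, some $b$ in $S(L,\epsilon)$ satisfies $\|bx\|\leq\epsilon\|x\|_0$.
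\end{lem}

\begin{proof}
Take $L$ for which the property fails. For $\|x\|_0=1$, apply Lemma \ref{lem:separate} to the set $\{[x\otimes v]:\|v\|\leq1\}$. The general case follows by scaling.
\end{proof}

\subsection{The Taylor spectrum}\label{sub:taylor}

Let $T$ be a commuting $d$-tuple on $X$, and put $N=2^d$. Identify $X\otimes\Lambda\mathbb{C}^d$ with $X^N$, equipped with the maximum norm. Let $E_i$ denote exterior multiplication by the $i$-th basis vector, so that $E_iE_j^*+E_j^*E_i=\delta_{ij}I$. For $\lambda$ in $\mathbb{C}^d$, put
\[
\partial_\lambda=\sum_{i=1}^d(T_i-\lambda_i)\otimes E_i.
\]
Then $\partial_\lambda^2=0$. The \textbf{Taylor spectrum} $\sigma(T)$ is the set of $\lambda$ for which the range of $\partial_\lambda$ is not equal to its kernel \cite{Tay70}.

An \textbf{$H^\infty(\Omega)$ functional calculus} for $T$ is a $\kappa$-representation $\Phi$ of $H^\infty(\Omega)$, for some $\kappa$, such that $\Phi(z_i)=T_i$. For $\lambda$ in $\Omega$, every $a$ in $H^\infty(\Omega)$ can be written as $a=a(\lambda)+\sum_i(z_i-\lambda_i)a_i$, where the norms $\|a_i\|_\infty$ are at most $\|a\|_\infty$ times a constant depending on $\lambda$. For the polydisk, take successive difference quotients. For the ball, see \cite[Section 6.6]{Rud80}. The operator $h_a=\sum_i\Phi(a_i)\otimes E_i^*$ satisfies
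\begin{equation}\label{eq:homotopy}
\partial_\lambda h_a+h_a\partial_\lambda=(\Phi(a)-a(\lambda))\otimes I,\qquad\|h_a\|\leq c_\lambda\|a\|_\infty,
\end{equation}
with $c_\lambda$ independent of $a$. It follows that $a(\lambda)\in\sigma(\Phi(a))$ for $\lambda$ in $\sigma(T)\cap\Omega$. For a polynomial $p$, the same computation gives $p(\lambda)\in\sigma(p(T))$ without any assumption on $T$.

\section{Exact factorization}\label{sec:factor}

In this section, fix a $\kappa$-representation of a uniform dual algebra $A$ on $X$ that has property $\cF(\epsilon)$ for an admissible norm $\|\cdot\|_0$. Put
\begin{equation}\label{eq:constants}
\eta=\frac{\epsilon}{5+2\kappa},\qquad\theta=1-\eta,\qquad C=\frac{\kappa}{1-\sqrt\theta}.
\end{equation}

\subsection{The cross terms}

The next lemma is our substitute for property $\mathcal{X}_{0,1}$. Either the error can be reduced by moving only one of the two vectors, or else the algebra contains elements that make both cross terms small.

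\begin{lem}\label{lem:step}
Given $x$ in $X$, $y$ in $X^*$, $s,t>0$ and $L$ in $A_*$ with $\|L\|\leq st$, there are $u$ in $X$ and $v$ in $X^*$ such that
\begin{enumerate}
\item $\|u\|_0\leq\kappa s$ and $\|v\|\leq\kappa t$,
\item $\|[u\otimes y]\|\leq2st$ and $\|[x\otimes v]\|\leq2st$,
\item $\|[x\otimes y]+L-[(x+u)\otimes(y+v)]\|\leq\theta st$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $x$, $y$ and $L$ by $x/s$, $y/t$ and $L/(st)$, we may assume that $s=t=1$. If $\|L-[u\otimes y]\|\leq\theta$ for some $u$ with $\|u\|_0\leq1$, take this $u$ and $v=0$. If $\|L-[x\otimes v]\|\leq\theta$ for some $v$ with $\|v\|\leq1$, take this $v$ and $u=0$.

Otherwise, two applications of Lemma \ref{lem:separate} give $b$ and $c$ in $S(L,\eta)$ such that
\[
|(bw,y)|\leq\eta\|w\|_0\quad\text{for all }w\in X,\qquad\|cx\|\leq\eta.
\]
By Lemma \ref{lem:divide}, there is $L'$ with $\|L'\|\leq1$ and $\|L-bc\cdot L'\|\leq4\eta$. By property $\cF(\epsilon)$, there are $u'$ and $v'$ with $\|u'\|_0\leq1$, $\|v'\|\leq1$ and $\|L'-[u'\otimes v']\|\leq1-\epsilon$. Set $u=bu'$ and $v=c^*v'$, so that (1) holds. By \eqref{eq:module}, $[u\otimes v]=bc\cdot[u'\otimes v']$, and hence
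\[
\|L-[u\otimes v]\|\leq4\eta+1-\epsilon.
\]
For $a$ in $U$, we have
\[
|(au,y)|=|(bau',y)|\leq\kappa\eta,\qquad|(ax,v)|=|(acx,v')|\leq\kappa\eta.
\]
So both cross terms have norm at most $\kappa\eta<1$, which gives (2). The norm in (3) is at most $1-\epsilon+(4+2\kappa)\eta=\theta$.
\end{proof}

\subsection{The factorization theorem}

\begin{thm}\label{thm:factor}
Given $x$ in $X$, $y$ in $X^*$, $s,t>0$ and $L$ in $A_*$ with $\|L\|\leq st$, there are $u$ in $X$ and $v$ in $X^*$ such that $\|u\|_0\leq Cs$, $\|v\|\leq Ct$ and
\[
[(x+u)\otimes(y+v)]=[x\otimes y]+L.
\]
Moreover, we can write $u=\sum_{k\geq0}u_k$ and $v=\sum_{k\geq0}v_k$ so that, with $x_k=x+\sum_{j<k}u_j$ and $y_k=y+\sum_{j<k}v_j$,
\begin{enumerate}
\item $\|u_k\|_0\leq\kappa\theta^{k/2}s$ and $\|v_k\|\leq\kappa\theta^{k/2}t$,
\item $\|[u_k\otimes y_k]\|\leq2\theta^kst$ and $\|[x_k\otimes v_k]\|\leq2\theta^kst$.
\end{enumerate}
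\end{thm}

\begin{proof}
Suppose that $L_k=[x\otimes y]+L-[x_k\otimes y_k]$ has norm at most $\theta^kst$, as it does for $k=0$. Apply Lemma \ref{lem:step} to $x_k$, $y_k$, $\theta^{k/2}s$, $\theta^{k/2}t$ and $L_k$. We obtain $u_k$ and $v_k$ satisfying (1) and (2), with $\|L_{k+1}\|\leq\theta^{k+1}st$. By (1), the two series converge in norm and satisfy the stated bounds. Since $L_k\to0$, the identity follows.
\end{proof}

\section{Uniform algebras of Hilbert space operators}\label{sec:hilbert}

In this section, $\cA$ is a $\kappa$-uniform algebra on a Hilbert space $H$.

\subsection{Approximate factorization}

Fix an operator $W$ that commutes with $\cA$ and satisfies $r(W)\leq1$, and define an admissible norm by
\begin{equation}\label{eq:norm}
\|x\|_0^2=\|x\|^2+\|Wx\|^2.
\end{equation}
The principal case is $W=0$.

\begin{lem}\label{lem:norming}
The closed convex hull of $\{[u\otimes v]:\|u\|_0\leq1,\ \|v\|\leq2\}$ contains the unit ball of $\cA_*$.
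\end{lem}

\begin{proof}
Let $a\in\cA$, and choose an approximate eigenvalue $\lambda$ of $a$ with $|\lambda|=r(a)$. The kernel of $a-\lambda$ on $\ell^\infty(H)/c_0(H)$ is nonzero and invariant under $W$. Since $r(W)\leq1$, the inequality $\|W\xi\|\geq\sqrt2\|\xi\|$ cannot hold for every $\xi$ in this kernel. Hence there are unit vectors $w_n$ in $H$ with $\|(a-\lambda)w_n\|\to0$ and $\|w_n\|_0\leq2$. Taking $u=w_n/2$ and $v=2w_n$, we see that
\[
r(a)\leq\sup\{|(au,v)|:\|u\|_0\leq1,\ \|v\|\leq2\}.
\]
The result now follows from \eqref{eq:distance}.
\end{proof}

The next proposition is the main technical step. If it were false, then each value of a suitable Gaussian random vector could be almost annihilated by an element of $\cA$ that acts almost like a fixed operator on an independent copy. We rule this out by rotating the two copies through $45$ degrees, a device familiar from the proof of Fernique's theorem.

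\begin{prop}\label{prop:hilbert}
There is $\epsilon>0$, depending only on $\kappa$, such that $\cA$ has property $\cF(\epsilon)$ for the norm \eqref{eq:norm}.
\end{prop}

\begin{proof}
Put $\delta=1/(140\kappa^2)$, fix an integer $m\geq4+32\kappa^2/\delta^2$, and put $\epsilon=1/(256m^3)$. Note that $6\kappa\epsilon\leq\delta$. Suppose that $\cF(\epsilon)$ fails. Let $L$ be given by Lemma \ref{lem:failure}, write $S=S(L,\epsilon)$, and fix $a$ in $S$.

\emph{Step 1: a Gaussian vector.} Let $L'$ be given by Lemma \ref{lem:products}. By Lemma \ref{lem:norming}, there is a convex combination $\sum_{i=1}^nt_i[u_i\otimes v_i]$ within $1/4$ of $L'$, where $\|u_i\|_0\leq1$ and $\|v_i\|\leq2$. Define a real linear map $G:\mathbb{R}^n\to H$ by
\[
G(\gamma)=\sum_{i=1}^n\gamma_i\sqrt{t_i}\,u_i.
\]
Let $g$ be a standard Gaussian vector in $\mathbb{R}^n$. For a random vector $\xi$ in $H$, write $\|\xi\|_2=(\mathbb{E}\|\xi\|^2)^{1/2}$. Then
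\[
\|G(g)\|_2^2\leq\mathbb{E}\|G(g)\|_0^2=\sum_it_i\|u_i\|_0^2\leq1.
\]
If $p$ is a product of $m$ elements of $S$, then
\[
\frac12\leq|L'(p)|\leq\frac14+2\sum_it_i\|pu_i\|\leq\frac14+2\|pG(g)\|_2,
\]
and therefore
\begin{equation}\label{eq:lower}
\|pG(g)\|_2\geq1/8.
\end{equation}

\emph{Step 2: making the slice act almost like $a$.} Set $c_0=I$. Suppose that $c_{j-1}$ has been defined and that some $b$ in $S$ satisfies $\|(a-b)^2c_{j-1}G(g)\|_2>\delta$. In that case, set
\[
c_j=\Big(\frac{a+b}2\Big)^2c_{j-1},\qquad e_j=\Big(\frac{a-b}2\Big)^2c_{j-1}.
\]
The parallelogram law gives $|e_j|+|c_j|\leq|c_{j-1}|$ on $\Delta$. So after $k$ steps we have $\sum_{j\leq k}|e_j|\leq1$, and $\sum_{j\leq k}\pm e_j$ belongs to $U$ for every choice of signs. Averaging over the signs gives
\[
\frac{k\delta^2}{16}\leq\sum_{j\leq k}\|e_jG(g)\|_2^2\leq\kappa^2.
\]
Hence the process stops at some $k\geq0$ with $2k+4\leq m$. Put $Z(\gamma)=c_kG(\gamma)$. Since the process has stopped,
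\begin{equation}\label{eq:flat}
\|(a-b)^2Z(g)\|_2\leq\delta\quad\text{for every }b\in S.
\end{equation}
Since $S$ is convex, $a^{m-2k}c_k$ is a product of $m$ elements of $S$. As $\|a^{m-2k-4}\|\leq\kappa$, it follows from \eqref{eq:lower} that
\begin{equation}\label{eq:lower2}
\|a^4Z(g)\|_2\geq\frac1{8\kappa}.
\end{equation}

\emph{Step 3: rotation.} By the choice of $L$, the open sets
\[
\{\gamma:\|bG(\gamma)\|<\epsilon\|G(\gamma)\|_0+\epsilon\},\quad b\in S,
\]
cover $\mathbb{R}^n$. A countable subcover yields a countably valued Borel map $\gamma\mapsto b_\gamma\in S$ with $\|b_gG(g)\|_2\leq2\epsilon$. Put
\[
f_\gamma=(2a-b_\gamma)b_\gamma=a^2-(a-b_\gamma)^2.
\]
Both $f_\gamma$ and $(2a-b_\gamma)c_k$ have operator norm at most $3\kappa$. Let $g'$ be an independent copy of $g$. Then
\begin{equation}\label{eq:two}
\|f_gZ(g)\|_2\leq6\kappa\epsilon\leq\delta,\qquad\|(a^2-f_g)Z(g')\|_2\leq\delta,
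\end{equation}
where the second inequality follows from \eqref{eq:flat} by conditioning on $g$.

Let $h=(g+g')/\sqrt2$ and $h'=(g'-g)/\sqrt2$. The pair $(h,h')$ has the same distribution as $(g,g')$, so it also satisfies \eqref{eq:two}. Using $g'=\sqrt2h-g$, $h'=\sqrt2g'-h$ and the commutativity of $\cA$, we obtain the identity
\begin{align*}
a^4Z(h')={}&a^2(a^2-f_h)Z(h')-a^2f_hZ(h)+\sqrt2f_h(a^2-f_g)Z(g')\\
&+2f_gf_hZ(h)-\sqrt2f_hf_gZ(g).
\end{align*}
Indeed, the last two terms add up to $\sqrt2f_hf_gZ(g')$, so the last four add up to $a^2f_hZ(h')$. Applying \eqref{eq:two} to each term gives
\[
\|a^4Z(h')\|_2\leq(1+1+3\sqrt2+6+3\sqrt2)\kappa\delta<17\kappa\delta<\frac1{8\kappa}.
\]
This contradicts \eqref{eq:lower2}.
\end{proof}

For the rest of this section, $\theta$ and $C$ are the constants \eqref{eq:constants} for this value of $\epsilon$. They depend only on $\kappa$. Taking $W=0$ and $x=y=0$ in Theorem \ref{thm:factor}, we obtain the following result.

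\begin{thm}\label{thm:A1}
Let $\cA$ be a $\kappa$-uniform algebra on $H$. For every weak-* continuous functional $L$ on $\cA$, there are $x$ and $y$ in $H$ such that $L=[x\otimes y]$ and $\|x\|\|y\|\leq C^2\|L\|$.
\end{thm}

\subsection{Reflexivity}

Let $\cB$ be the weakly closed algebra of all operators that leave invariant every invariant subspace of $\cA$. The algebra $\cA$ is \textbf{reflexive} if $\cB=\cA$. For $B$ in $\cB$, the vector $Bx$ lies in the closure of $\cA x$, so
\begin{equation}\label{eq:alglat}
[x\otimes y]=0\quad\text{implies}\quad(Bx,y)=0.
\end{equation}
Our strategy is to show that Theorem \ref{thm:A1} also applies to $\cB$.

\begin{lem}\label{lem:maximum}
If $B$ in $\cB$ commutes with $\cA$, then $\|B\|\leq6\kappa C^2r(B)$.
\end{lem}

\begin{proof}
Let $\rho>r(B)$, and use the norm \eqref{eq:norm} with $W=B/\rho$. Let $x$ and $y$ be unit vectors. Apply Theorem \ref{thm:factor} with $L=-[x\otimes y]$, $s=2\kappa C$ and $t=1/(2C)$. This gives $u$ and $v$ with $\|Bu\|\leq2\kappa C^2\rho$, $\|v\|\leq1/2$ and $[(x+u)\otimes(y+v)]=0$. By \eqref{eq:alglat},
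\[
|(Bx,y)|\leq|(Bx,v)|+|(Bu,y+v)|\leq\tfrac12\|B\|+3\kappa C^2\rho.
\]
Take the supremum over $x$ and $y$, and let $\rho$ decrease to $r(B)$.
\end{proof}

For $R\geq1$, let $F(R)$ be the supremum of $|(Bx,y)|$ over all $B$ in $\cB$ and $x,y$ in $H$ such that
\[
\|B\|\leq1,\qquad\|x\|\|y\|\leq R,\qquad\|[x\otimes y]\|\leq1.
\]
Clearly $F(R)\leq R$. The estimates for the cross terms give a much better bound.

\begin{lem}\label{lem:growth}
There is an integer $q\geq1$ such that $F(e^\tau)\leq4(2\tau)^q$ for $\tau\geq1$.
\end{lem}

\begin{proof}
Let $B$, $x$ and $y$ be as in the definition of $F(R)$. We may assume that $x$ and $y$ are nonzero and, after rescaling, that $\|x\|=\|y\|\leq\sqrt R$. Apply Theorem \ref{thm:factor} with $W=0$, $s=t=1$ and $L=-[x\otimes y]$. By \eqref{eq:alglat}, $(Bx_k,y_k)\to0$, so
\[
|(Bx,y)|\leq\sum_{k\geq0}\big(|(Bu_k,y_k)|+|(Bx_k,v_k)|+|(Bu_k,v_k)|\big).
\]
The vectors $x_k$ and $y_k$ have norm at most $(1+C)\sqrt R$. Put $\alpha_k=\kappa(1+C)\theta^{k/2}$. Then
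\[
\|u_k\|\|y_k\|\leq\alpha_k\sqrt R,\qquad\|[u_k\otimes y_k]\|\leq2\theta^k\leq\alpha_k.
\]
Hence $|(Bu_k,y_k)|\leq\alpha_kF(\sqrt R)$. The same bound holds for $|(Bx_k,v_k)|$, and $|(Bu_k,v_k)|\leq\kappa^2\theta^k$. Summing over $k$, we find an integer $q\geq1$, depending only on $\kappa$, such that
\[
1+F(R)\leq2^q\big(1+F(\sqrt R)\big),\quad R\geq1.
\]
If $2^{j-1}\leq\tau<2^j$, then $j$ applications of this inequality give $F(e^\tau)\leq2^{qj}(1+e)\leq4(2\tau)^q$.
\end{proof}

\begin{lem}\label{lem:commute}
Every element of $\cB$ commutes with $\cA$.
\end{lem}

\begin{proof}
For $a$ in $\cA$, define $D_a:\cB\to\cB$ by $D_a(B)=Ba-aB$. By \eqref{eq:module}, we have $[e^{za}x\otimes(e^{-za})^*y]=[x\otimes y]$ for $z$ in $\mathbb{C}$. This functional has norm at most $1$ when $\|x\|\|y\|\leq1/\kappa$. So for $B$ in the unit ball of $\cB$,
\[
\Big\|\sum_{n\geq0}\frac{z^n}{n!}D_a^n(B)\Big\|=\|e^{-za}Be^{za}\|\leq\kappa F(e^{2|z|\|a\|}).
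\]
By Lemma \ref{lem:growth}, this entire function is a polynomial of degree at most $q$. Thus $D_a^{q+1}=0$. The maps $D_a$ commute and depend linearly on $a$, so by polarization, every product of $q+1$ of them is zero.

Let $n\geq0$ be the least integer such that every product of $n+1$ of these maps is zero, and suppose that $n\geq1$. Then there is a nonzero operator $B=D_{a_1}\cdots D_{a_n}(B')$ in $\cB$, and it commutes with $\cA$. The Kleinecke-Shirokov theorem \cite{Kle57} states that a commutator $PQ-QP$ that commutes with $Q$ is quasinilpotent. With $Q=a_1$, it gives $r(B)=0$. Then $B=0$ by Lemma \ref{lem:maximum}, a contradiction. Hence $n=0$.
\end{proof}

\begin{thm}\label{thm:reflexive}
Every $\kappa$-uniform algebra is reflexive.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:maximum} and \ref{lem:commute}, the algebra $\cB$ is $6\kappa C^2$-uniform. We finish with a standard argument (see \cite{LS75}). Let $L$ be a weak-* continuous functional on $\cB$ that vanishes on $\cA$. By Theorem \ref{thm:A1} applied to $\cB$, there are $x$ and $y$ with $L(B)=(Bx,y)$ for all $B$ in $\cB$. Then $L=0$ by \eqref{eq:alglat}. Since $\cA$ is weak-* closed, it follows that $\cA=\cB$.
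\end{proof}

\begin{cor}\label{cor:domain}
Let $G$ be a bounded open subset of $\mathbb{C}^d$, and let $\Phi:H^\infty(G)\to B(H)$ be a weak-* continuous unital homomorphism that is bounded below. Then the range of $\Phi$ is reflexive and has property $\mathbb{A}_1$.
\end{cor}

\begin{proof}
The range is weak-* closed by the closed range theorem. Applying the lower bound to the powers of $f$ gives $r(\Phi(f))\geq\|f\|_\infty$, so the range is $\|\Phi\|$-uniform. Now apply Theorems \ref{thm:A1} and \ref{thm:reflexive}.
\end{proof}

\section{Tuples with dominating spectrum}\label{sec:tuples}

We now return to a commuting $d$-tuple $T$ on a Banach space $X$. Recall that $\Omega$ is the polydisk or the ball, and that $N=2^d$.

\subsection{Approximate factorization on a Banach space}

In this subsection we assume that $T$ has an $H^\infty(\Omega)$ functional calculus $\Phi$ with $\|\Phi\|\leq\kappa$, and $U$ denotes the unit ball of $H^\infty(\Omega)$. The Gaussian argument is no longer available. In its place we use the fact that an element of the Koszul complex has only $N$ coordinates.

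\begin{lem}\label{lem:point}
Given $\lambda$ in $\sigma(T)\cap\Omega$ and $0<\tau<1$, there is a unit vector $x$ in $X$ such that $\|ax\|>\tau^N/(2\kappa)$ for every $a$ in $U$ with $|a(\lambda)|\geq\tau$.
\end{lem}

\begin{proof}
Suppose not, and let $w=(w_1,\ldots,w_N)$ belong to the kernel of $\partial_\lambda$. For each $j$, there is $b_j$ in $U$ with $|b_j(\lambda)|\geq\tau$ and $\|b_jw_j\|\leq\tau^N\|w_j\|/(2\kappa)$. The product $a=b_1\cdots b_N$ satisfies $|a(\lambda)|\geq\tau^N$ and $\|aw\|\leq\tau^N\|w\|/2$. By \eqref{eq:homotopy},
\[
w=w'+\partial_\lambda w'',\qquad\text{where }w'=\frac{aw}{a(\lambda)}\text{ and }w''=-\frac{h_aw}{a(\lambda)}.
\]
Here $w'$ lies in the kernel of $\partial_\lambda$, $\|w'\|\leq\|w\|/2$ and $\|w''\|\leq c_\lambda\tau^{-N}\|w\|$. Repeating this with $w'$ in place of $w$, and summing a geometric series, we find that $w$ lies in the range of $\partial_\lambda$. This contradicts $\lambda\in\sigma(T)$.
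\end{proof}

The weighted geometric mean in the next proof is suggested by Zenger's lemma, which has a similar role in \cite{AM04}.

\begin{prop}\label{prop:banach}
If $\sigma(T)$ is dominating, then $\Phi$ has property $\cF(\epsilon)$ for the original norm of $X$, with $\epsilon=20^{-2N}/2$.
\end{prop}

\begin{proof}
Suppose not, and let $L$ be given by Lemma \ref{lem:failure}. Since $\sigma(T)$ is dominating, \eqref{eq:distance} shows that $L$ is within $\epsilon$ of a functional $a\mapsto\sum_{j=1}^mt_j\omega_ja(\lambda_j)$, where $\lambda_j\in\sigma(T)\cap\Omega$, $|\omega_j|=1$, $t_j>0$ and $\sum_jt_j=1$. Define a multiplicative function on $H^\infty(\Omega)$ by
\[
\Gamma(a)=\prod_{j=1}^m|a(\lambda_j)|^{t_j}.
\]

Given $x$ in $X$, choose $b$ in $S(L,\epsilon)$ with $\|bx\|\leq\epsilon\|x\|$. Then $\sum_jt_j|b(\lambda_j)|\geq1-2\epsilon$, so the indices with $|b(\lambda_j)|<1/2$ have total weight at most $4\epsilon$. For $z$ in $\mathbb{C}$, the mean of $\log|z+\epsilon\zeta|$ over the circle $|\zeta|=1$ is $\log\max\{|z|,\epsilon\}$. Hence there is a unimodular $\zeta$ such that
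\[
\Gamma(b+\epsilon\zeta)\geq\tfrac12\epsilon^{4\epsilon}\geq\tfrac12e^{-4/e}>\tfrac1{10}.
\]
The function $b'=(b+\epsilon\zeta)/2$ belongs to $U$, and satisfies $\Gamma(b')\geq1/20$ and $\|b'x\|\leq\epsilon\|x\|$. Repeat this with $b'x$ in place of $x$, and multiply the functions obtained. Since $\Gamma(a)\leq\max_j|a(\lambda_j)|$, we conclude that for every $x$ in $X$ and $k\geq1$, there is $a$ in $U$ such that
\begin{equation}\label{eq:kill}
\|ax\|\leq\epsilon^k\|x\|,\qquad\max_j|a(\lambda_j)|\geq20^{-k}.
\end{equation}

Fix $k$ with $2^k\geq16\kappa^2m^2$. Let $x_j$ be the unit vector given by Lemma \ref{lem:point} for $\lambda_j$ and $\tau=20^{-2k}$. For $s$ in $[0,1]^m$, put $x(s)=\sum_js_jx_j$. Let $O_j$ be the set of all $s$ for which some $a$ in $U$ satisfies
\[
\|ax(s)\|<2m\epsilon^k,\qquad|a(\lambda_j)|\geq20^{-k}.
\]
These sets are relatively open, and they cover the cube by \eqref{eq:kill}. So some $O_j$ has Lebesgue measure at least $1/m$. By Fubini's theorem, it contains points $s$ and $s'$ that differ only in the $j$-th coordinate, with $|s_j-s_j'|\geq1/(2m)$. Let $a$ and $a'$ be the corresponding functions. Then $|(aa')(\lambda_j)|\geq\tau$ and
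\[
|s_j-s_j'|\,\|aa'x_j\|\leq\|a'ax(s)\|+\|aa'x(s')\|\leq4\kappa m\epsilon^k.
\]
By the choice of $x_j$, this gives $20^{-2Nk}/(2\kappa)<8\kappa m^2\epsilon^k$. In other words $2^k<16\kappa^2m^2$, contrary to the choice of $k$.
\end{proof}

\subsection{The functional calculus}

The reduction to tuples with an $H^\infty(\Omega)$ functional calculus follows familiar lines (compare \cite{Apo80}). A subspace is \textbf{hyperinvariant} for an operator or a tuple if it is invariant under every operator that commutes with it. We need two classical facts.
\begin{enumerate}
\item[(a)] Let $Q$ be a nonscalar power bounded operator on a reflexive Banach space. If neither $Q^n$ nor $Q^{*n}$ tends strongly to zero, then $Q$ has a nontrivial hyperinvariant subspace. See \cite[Theorem II.5.4]{SF70} for Hilbert space and \cite[Theorem 5.1.9]{CF68} for reflexive spaces.
\item[(b)] Let $\Omega$ be the ball, and let $\mu$ be a complex measure on the sphere such that $\mu(E)=0$ for every subset $E$ of the sphere that is a peak set for the ball algebra. Then integration against $\mu$ extends from the ball algebra to a weak-* continuous functional on $H^\infty(\Omega)$. This combines the Glicksberg-K\"onig-Seever decomposition, the theorems of Henkin and Valskii, and the fact that compact totally null sets are peak sets. See \cite[Chapters 9 and 10]{Rud80}.
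\end{enumerate}

\begin{lem}\label{lem:calculus}
Let $T$ be a tuple on a reflexive Banach space $X$ that is polynomially bounded over $\Omega$, with $\sigma(T)\cap\Omega\neq\varnothing$. If $T$ has no nontrivial hyperinvariant subspace, then $T$ has an $H^\infty(\Omega)$ functional calculus.
\end{lem}

\begin{proof}
The Fej\'er means of the homogeneous expansion show that the polynomials in $U$ are weak-* dense in $U$. It is enough to prove that for $x$ in $X$ and $y$ in $X^*$, the functional $p\mapsto(p(T)x,y)$ has a weak-* continuous extension $L_{x,y}$ to $H^\infty(\Omega)$. Indeed, the extension is then unique and has norm at most $\kappa\|x\|\|y\|$. Since $X$ is reflexive, the formula $(\Phi(f)x,y)=L_{x,y}(f)$ defines operators on $X$, and $\Phi$ is multiplicative by separate continuity. Fix $\lambda$ in $\sigma(T)\cap\Omega$.

Suppose that $\Omega$ is the polydisk. If $T_i$ is a scalar, then it equals $\lambda_i$, so $T_i^n\to0$. Together with (a), this shows that for each $i$, either $T_i^n$ or $T_i^{*n}$ tends strongly to zero. Let $V_{n,i}$ be the $n$-th de la Vall\'ee Poussin mean in the variable $z_i$. It has norm at most $3$ on $H^\infty(\Omega)$, fixes the terms of degree at most $n$ in $z_i$, and removes those of degree at least $2n$. Put $V_n=V_{n,1}\cdots V_{n,d}$. For a polynomial $p$ in $U$, telescoping gives $p-V_np=\sum_iz_i^np_i$, where the $p_i$ are polynomials with $\|p_i\|_\infty\leq4\cdot3^{d-1}$. Hence
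\[
|((p-V_np)(T)x,y)|\leq4\cdot3^{d-1}\kappa\sum_{i=1}^d\min\{\|T_i^nx\|\|y\|,\|x\|\|T_i^{*n}y\|\},
\]
and the right side tends to zero. The functionals $f\mapsto((V_nf)(T)x,y)$ involve only finitely many Taylor coefficients, so they are weak-* continuous. They converge uniformly on the polynomials in $U$, and therefore in norm. Their limit is the required extension.

Suppose that $\Omega$ is the ball. The polynomial calculus extends by continuity to the ball algebra, and there are measures $\mu_{x,y}$ on the sphere such that $(f(T)x,y)=\int f\,d\mu_{x,y}$. Let $f$ peak on a subset $E$ of the sphere. By Section \ref{sub:taylor} and continuity, $\|f(T)-I\|\geq|f(\lambda)-1|>0$. So the hyperinvariant subspace $\ker(f(T)-I)$ is zero. By dominated convergence, $(f(T)^nx,y)\to\mu_{x,y}(E)$ for every $y$. Since $X$ is reflexive, $f(T)^nx$ converges weakly. The limit is fixed by $f(T)$, so it is zero. Thus $\mu_{x,y}(E)=0$, and (b) applies.
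\end{proof}

\subsection{The invariant subspace theorem}

\begin{thm}\label{thm:main}
Let $\Omega$ be the unit polydisk or the unit ball in $\mathbb{C}^d$, and let $T$ be a commuting $d$-tuple on a reflexive Banach space $X$. If $T$ is polynomially bounded over $\Omega$ and its Taylor spectrum is dominating, then $T_1,\ldots,T_d$ have a nontrivial common invariant subspace.
\end{thm}

\begin{proof}
A hyperinvariant subspace is invariant, so by Lemma \ref{lem:calculus} we may assume that $T$ has an $H^\infty(\Omega)$ functional calculus. By Proposition \ref{prop:banach} and Theorem \ref{thm:factor}, there are $x$ in $X$ and $y$ in $X^*$ such that
\[
(p(T)x,y)=p(0)
\]
for every polynomial $p$. In particular, $(x,y)=1$. The closure $M$ of $\{p(T)x:p(0)=0\}$ is invariant and annihilated by $y$, so $M\neq X$. If $M\neq0$, we are done. If $M=0$, then $\mathbb{C}x$ is invariant. It is a proper subspace, since a tuple on a one-dimensional space has a one-point spectrum, which is not dominating.
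\end{proof}

The reflexivity of $X$ was used only in Lemma \ref{lem:calculus}. So the conclusion holds on every Banach space if $T$ is assumed to have an $H^\infty(\Omega)$ functional calculus. On Hilbert space, the invariant subspaces of such a tuple determine the algebra it generates.

\begin{cor}
Let $T$ be a commuting tuple on a Hilbert space that is polynomially bounded over $\Omega$ and has dominating Taylor spectrum. Suppose that $T$ has an $H^\infty(\Omega)$ functional calculus $\Phi$, as it does if it has no nontrivial hyperinvariant subspace. Then the weakly closed unital algebra generated by $T$ is equal to $\Phi(H^\infty(\Omega))$, and it is reflexive.
\end{cor}

\begin{proof}
The map $\Phi$ is weak-* continuous, because it is bounded and all of its vector functionals are weak-* continuous. By Section \ref{sub:taylor} and the hypothesis on the spectrum, $\|\Phi(f)\|\geq\|f\|_\infty$. By Corollary \ref{cor:domain}, the range of $\Phi$ is reflexive, and in particular weakly closed. The polynomials in $T$ are weak-* dense in it.
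\end{proof}

We note two limits of the method. The constant in Theorem \ref{thm:A1} is large even for $\kappa=1$, so we do not recover the sharp constant known for one contraction \cite{Ber88}. We also say nothing about tuples whose spectrum merely contains the torus. For those, the functional calculus can have a kernel \cite{Oct92}.

\end{document}
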